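\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{con}[thm]{Condition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Absolutely continuous spectrum for random Stark Hamiltonians in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the continuum Anderson model with bounded centred couplings and a Lipschitz single-site potential almost surely has purely absolutely continuous spectrum in every non-zero constant electric field.
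The dimension and the strength of the disorder are arbitrary.
This extends to all dimensions the delocalization found in dimension one by Bentosela, Carmona, Duclos, Simon, Souillard and Weder.
We also obtain a limiting absorption bound and Rellich's theorem.
The proof rests on a single commutator estimate, in which the conjugate operator is normalized by the classical velocity and carries an exponential weight.
Randomness enters only through a matrix concentration inequality.
\end{abstract}

\section{Introduction}

Given $d\ge1$ and $F\in\R^d\setminus\{0\}$, we study the Stark Hamiltonian
$$
H=-\Delta-F\cdot x+V
$$
on $\mathcal H=L^2(\R^d)$.
The potential $V$ is real, bounded and random, and it does not decay in any direction.
The operator is essentially self-adjoint on $C_0^\infty(\R^d)$ by the Faris--Lavine theorem \cite[Theorem X.38]{rs}, so the domain $\mathcal D(H)$ of its closure consists of all $u\in\mathcal H$ with $Hu\in\mathcal H$.

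When $F=0$, such potentials produce Anderson localization, see e.g.\ \cite{gk}.
When $d=1$, it has been known since 1983 that any non-zero field destroys localization for smooth potentials \cite{bc}.
We prove that this happens in every dimension.
No smallness is assumed, so the random force $-\nabla V$ may be much stronger than $F$, and the total potential may have local wells throughout space.

Our starting point is Itakura's proof of Rellich's theorem for repulsive Hamiltonians \cite{i}.
There the conjugate operator is the momentum along the force divided by the classical speed, and a weight is placed inside the commutator, following Ito and Skibsted \cite{is}.
We use the same kind of operator, with a weight designed to absorb the random force wherever this force fails to average out.

\subsection{Setting}

We write $x=(s,y)$, where $s=F\cdot x/|F|$ and $y$ is the component of $x$ orthogonal to $F$.
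For $d=1$ we put $y=0$.
Inner products are antilinear in the first argument, $B(c,r)$ is the ball with centre $c$ and radius $r$, and $t_+=\max\{t,0\}$.
Fix $\chi\in C^\infty(\R)$ with $\chi'\le0$, $\chi(t)=1$ for $t\le1$ and $\chi(t)=0$ for $t\ge2$.

\begin{con}\label{con:random}
$V=\sum_{j\in\Z^d}V_j$, where the $V_j$ are independent real random Lipschitz functions.
There are constants $r_0,M>0$ such that almost surely
$$
\supp V_j\subset B(j,r_0),\qquad |V_j|+|\nabla V_j|\le M\qquad(j\in\Z^d).
$$
The mean $\mathbb E\,V(x)$ does not depend on $x$.
\end{con}

The main example is the Anderson model
$$
V(x)=\sum_{j\in\Z^d}\omega_j\,v(x-j),
$$
with $v$ Lipschitz and compactly supported, and with independent, uniformly bounded couplings $\omega_j$ of mean zero.
Bernoulli couplings are allowed.
If $\sum_jv(\cdot-j)$ is constant, any common mean is allowed.
Another example is the displacement model $\sum_jv(x-j-\xi_j)$, with independent $\xi_j$ uniformly distributed in the unit cube.

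We shall use only one property of these potentials: the force is small on waves of large and nearly definite kinetic energy.

\begin{con}\label{con:det}
$V$ is real, bounded and Lipschitz, and there are $\sigma,\theta\in(0,1]$ and $C>0$ with the following property.
If $k\ge1$, $|c|\le\theta k^{10}$ and $w\in C_0^\infty(B(c,\theta\sqrt k))$, then
\begin{equation}\label{shell}
\Big|\int(\nabla V)|w|^2\,dx\Big|\le Ck^{-\sigma}\Big(\|w\|^2+k^{-1}\|(\Delta+k^2)w\|^2\Big).
\end{equation}
\end{con}

For bounded $k$ the inequality \eqref{shell} is trivial.
Condition \ref{con:det} does not involve $F$, and it is preserved by rotations and dilations, with new constants $\theta$ and $C$.

Let $\mathbf 1_0$ be the characteristic function of $\{s<2\}$, and let $\mathbf 1_\nu$, $\nu\ge1$, be that of $\{2^\nu\le s<2^{\nu+1}\}$.
The Agmon--H\"ormander spaces for our problem are
\begin{align*}
\mathcal B^*&=\Big\{u\in L^2_{\rm loc}(\R^d)\ \Big|\ \sup_{\nu\ge0}2^{-\nu/4}\|\mathbf 1_\nu u\|<\infty\Big\},\\
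\mathcal B_0^*&=\Big\{u\in\mathcal B^*\ \Big|\ \lim_{\nu\to\infty}2^{-\nu/4}\|\mathbf 1_\nu u\|=0\Big\}.
\end{align*}
Clearly $\mathcal H\subset\mathcal B_0^*$.
Finally, for $\gamma,\tau>0$ we set
$$
\Xi_{\gamma,\tau}(x)=(1+|s|)^{-\gamma}\exp\big(-\tau(|y|^{1/2}-s)_+\big).
$$

\subsection{Results}

Our main theorem says that no localization survives in an electric field.

\begin{thm}\label{thm:main}
Suppose Condition \ref{con:random}.
Then with probability one, for all $F\in\R^d\setminus\{0\}$ simultaneously, the spectrum of $H$ is purely absolutely continuous and the conclusions of Theorem \ref{thm:det} hold.
\end{thm}

\begin{thm}\label{thm:det}
Suppose Condition \ref{con:det}, and let $F\ne0$.
\begin{itemize}
\item[(1)] There is $\tau>0$ such that for all $\gamma>1/4$ and $\Lambda>0$
$$
\sup_{|\re z|\le\Lambda,\ \im z\ne0}\big\|\Xi_{\gamma,\tau}(H-z)^{-1}\Xi_{\gamma,\tau}\big\|<\infty .
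$$
\item[(2)] If $\lambda\in\R$ and $u\in\mathcal B_0^*$ is a distributional solution of $(H-\lambda)u=0$, then $u=0$.
\end{itemize}
\end{thm}

By (1), the function $\langle f,(H-z)^{-1}f\rangle$ is locally bounded up to the real axis for every $f\in C_0^\infty(\R^d)$.
Hence \cite[Theorem XIII.20]{rs} gives the following.

\begin{cor}\label{cor}
Under Condition \ref{con:det}, $H$ has neither eigenvalues nor singular continuous spectrum for any $F\neq0$.
\end{cor}

The closest earlier work is that of Bentosela, Carmona, Duclos, Simon, Souillard and Weder \cite{bc}.
They proved pure absolute continuity for $d=1$ and bounded potentials with enough bounded derivatives.
Kiselev \cite{k} and Christ and Kiselev \cite{ck} showed that absolutely continuous spectrum persists for much rougher one-dimensional potentials.
Some regularity is needed: for random point interactions a weak field leaves the spectrum pure point, see Delyon, Simon and Souillard \cite{dss} and Frank and Larson \cite{fl}.

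For $d\ge2$, the classical theory treats perturbations that decay in a suitable sense, see Avron and Herbst \cite{ah}.
Adachi, Itakura, Ito and Skibsted \cite{aiis} proved Rellich's theorem and the limiting absorption principle for perturbations with a decaying force, by a method related to \cite{i}.
If $\sup\partial_sV<|F|$, the commutator of $H$ with the momentum $-i\partial_s$ is positive, and Mourre's method \cite{m} applies to smooth non-decaying $V$.
For a random potential this is an assumption of weak disorder.
To our knowledge, no result on pure absolute continuity was available for $d\ge2$ at large disorder.

Two difficulties appear when $d\ge2$.
First, on the line a fast particle feels only the mean of $V'$, which vanishes because $V$ is bounded.
In higher dimensions it can travel along a ridge of $V$, and $\partial_sV$ need not average out.
Randomness makes long ridges rare, and this is expressed by \eqref{shell}.
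Bourgain \cite{bo} exploited a similar smallness of random potentials between spherical shells in momentum space, in his work on decaying potentials.
Second, the region where the particle is slow is no longer compact, and far away in the $y$-directions every admissible local configuration of $V$ can occur.
Thus we cannot rely on a Mourre estimate with a compact remainder.
Instead we use a weight that grows exponentially in $s$ up to the surface $s\sim|y|^{1/4}$ and then levels off.
Exponentially weighted virial identities go back to \cite{fhhh}, and Carleman weights that level off were used by Burq \cite{bu} and by Cardoso and Vodev \cite{cv}.

The constancy of the mean is used in our proof.
We make no claim for a non-constant periodic mean, and in particular none for purely periodic $V$.

Subsection 1.3 shows that the space in Theorem \ref{thm:det}(2) cannot be enlarged to $\mathcal B^*$.
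Section 2 introduces the conjugate operator and the weight, and computes the commutator.
Section 3 contains the probabilistic estimate, the commutator estimate and the proofs of the theorems.

\subsection{Generalized eigenfunctions in $\mathcal B^*$}

Let $V=0$, $|F|=1$ and $\lambda\in\R$.
For $0\ne\psi\in C_0^\infty(\R^{d-1})$ put
$$
u(s,y)=\int \mathrm{Ai}(|\eta|^2-s-\lambda)\,e^{i\eta\cdot y}\psi(\eta)\,d\eta ,
$$
and put $u=\mathrm{Ai}(-s-\lambda)$ if $d=1$.
Airy's equation gives $(H-\lambda)u=0$.
By Plancherel's theorem and the asymptotics of $\mathrm{Ai}$, the integral $\int|u(s,y)|^2dy$ decays exponentially as $s\to-\infty$ and is $O(s^{-1/2})$ as $s\to\infty$.
Hence $0\ne u\in\mathcal B^*$.

\section{Preliminaries}

After a rotation, a dilation and multiplication of $H$ by a positive constant, we may assume that
$$
H=-\Delta-s+V .
$$
This does not affect Condition \ref{con:det} or the spaces $\mathcal B^*$ and $\mathcal B_0^*$.
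We write $\partial=\partial_s$, and primes denote derivatives of functions of one variable.

We fix $\Lambda>0$ and $\delta\in(0,\sigma/4]$, and put
$$
\tau=1+\|V\|_\infty^2 .
$$
The spectral parameter $z$ satisfies $|\re z|\le\Lambda$ and $|\im z|\le1$.
A large parameter $N\ge1$ will be chosen in Subsection 3.2.
Until then, constants $C$ may depend on $d,\chi,V,\Lambda,\delta$, but not on $N$, $z$ or the function being estimated.

\subsection{Conjugate operator and weight}

Set
$$
S(s)=N\chi(s/N)+s\big(1-\chi(s/N)\big).
$$
Then $S\ge N$, $s\le 2S$ and $|S^{(j)}|\le C_jS^{1-j}$, and $S=s$ for $s\ge2N$.
Far downstream the classical speed is proportional to $S^{1/2}$.
As in \cite{i}, we therefore take as conjugate operator
$$
A=\re\big(S^{-1/2}p_s\big),\qquad p_s=-i\partial .
$$

To define the weight, let
\begin{equation}\label{phi}
K(y)=16\,(N^8+|y|^2)^{1/8},\qquad
\varphi(s,y)=-\tau\int_s^\infty\chi\big(t/K(y)\big)\,dt ,
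\end{equation}
and
$$
\Theta=(2-S^{-\delta})e^{2\varphi},\qquad a=(2-S^{-\delta})S^{-1/2},\qquad m=S^{-1/2-\delta}.
$$
Then
\begin{equation}\label{a}
m\le S^{-1/2}\le a\le2S^{-1/2},\qquad |a^{(j)}|\le C_jaS^{-j},
\end{equation}
and a direct computation gives
\begin{equation}\label{virial}
a'<0\quad\text{and}\quad a+2sa'=2\delta m\qquad\text{for }s\ge2N .
\end{equation}

The function $\varphi$ is non-positive and vanishes for $s\ge2K$.
Its derivative $\partial\varphi=\tau\chi(s/K)$ lies in $[0,\tau]$ and equals $\tau$ for $s\le K$.
Moreover
$$
\nabla_y\varphi=-\tau\,\Psi(s/K)\nabla K,\qquad \Psi(t)=t\chi(t)+\int_t^\infty\chi(t')\,dt',
$$
where $\Psi$ is constant for $t\le1$ and vanishes for $t\ge2$.
We have $|\nabla^jK|\le C_jK^{1-4j}$, and $S\le2K$ on $\supp\varphi$.
It follows that
\begin{equation}\label{phibounds}
|\nabla\varphi|\le C,\qquad |\nabla_y\varphi|\le CS^{-3},\qquad |\nabla^2\varphi|+|\nabla^3\varphi|\le CS^{-1}.
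\end{equation}

For $u\in\mathcal D(H)$ we always write
$$
w=e^{\varphi}u,\qquad g=e^{\varphi}(H-z)u .
$$
These functions are related by
\begin{equation}\label{eq}
-\Delta w+2\nabla\varphi\cdot\nabla w+(q-s-z)w=g,\qquad q=V+\Delta\varphi-|\nabla\varphi|^2 .
\end{equation}
We also introduce
$$
D=a\partial+\tfrac12a',\qquad \tn{w}^2=\int m\big(|w|^2+S^{-1}|\nabla w|^2\big)\,dx .
$$
The operator $D$ is antisymmetric, and $e^{\varphi}De^{\varphi}=i\,\Theta^{1/2}A\Theta^{1/2}$.

\begin{lem}\label{lem:energy}
Let $\beta\ge0$, and let $\rho\ge0$ be a smooth function with $|\nabla^j\rho|\le CS^{-\beta}$ for $j=0,1,2$.
Then for $u\in C_0^\infty(\R^d)$
\begin{equation}\label{energy}
\int\rho|\nabla w|^2\,dx\le\int\rho s|w|^2\,dx+C\int S^{-\beta}\big(|w|^2+|g|^2\big)\,dx .
\end{equation}
In particular,
\begin{align}
\|Dw\|^2+\|S^{-1/2}\nabla w\|^2&\le C\big(\|w\|^2+\|g\|^2\big),\label{Abounded}\\
\tn{w}^2&\le C\int m|w|^2\,dx+C\|g\|^2.\label{triple}
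\end{align}
\end{lem}

\begin{proof}
Multiply \eqref{eq} by $\rho\bar w$, integrate and take the real part.
This gives
$$
\int\rho|\nabla w|^2\,dx=\int\Big(\rho(s+\re z-q)+\tfrac12\Delta\rho+\dv(\rho\nabla\varphi)\Big)|w|^2\,dx+\re\int\rho\bar wg\,dx ,
$$
and \eqref{energy} follows from \eqref{phibounds}.
For \eqref{Abounded} and \eqref{triple}, take $\rho=S^{-1}$ and $\rho=mS^{-1}$ respectively, and use $s\le2S$ and \eqref{a}.
\end{proof}

Since $\varphi\le0$, the bound \eqref{Abounded} shows that $u\mapsto Dw$ and $u\mapsto S^{-1/2}\nabla w$ are continuous from $\mathcal D(H)$, with the graph norm, to $L^2$.
This is the purpose of the factor $S^{-1/2}$ in $A$.

\subsection{The weighted commutator}

For real $z$, the quantity $2\re\langle Dw,g\rangle$ is the expectation of $i[H,\Theta^{1/2}A\Theta^{1/2}]$ in the state $u$.
We compute it for complex $z$ as well.

\begin{lem}\label{lem:comm}
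For $u\in C_0^\infty(\R^d)$,
\begin{equation}\label{comm}
2\re\langle Dw,g\rangle=\int\Big(a(1-\partial V)|w|^2+(2a'+4a\,\partial\varphi)|\partial w|^2\Big)dx+E,
\end{equation}
where
$$
|E|\le CN^{\delta-1}\tn{w}^2+2|\im z|\,\|Dw\|\,\|w\| .
$$
\end{lem}

\begin{proof}
We pair $Dw$ with each term of \eqref{eq} and integrate by parts:
\begin{align*}
2\re\langle Dw,-\Delta w\rangle&=\int\Big(2a'|\partial w|^2-\tfrac12a'''|w|^2\Big)dx,\\
2\re\langle Dw,(q-s)w\rangle&=\int a(1-\partial q)|w|^2\,dx,\\
2\re\langle Dw,2\nabla\varphi\cdot\nabla w\rangle&=\int\Big(4a(\partial\varphi)|\partial w|^2+4a\re\big(\overline{\partial w}\,\nabla_y\varphi\cdot\nabla_yw\big)\\
&\qquad\qquad-\dv(a'\nabla\varphi)|w|^2\Big)dx .
\end{align*}
As $\langle Dw,w\rangle$ is purely imaginary, the term containing $z$ contributes at most $2|\im z|\,\|Dw\|\,\|w\|$.
By \eqref{a} and \eqref{phibounds},
$$
|a'''|+a|\partial(q-V)|+|\dv(a'\nabla\varphi)|\le CaS^{-1},\qquad a|\nabla_y\varphi|\le CaS^{-2}.
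$$
It remains to note that $aS^{-1}\le2N^{\delta-1}m$.
\end{proof}

\section{Proofs of the theorems}

The proofs rest on two independent propositions, one probabilistic and one deterministic.

\begin{prop}\label{prop:random}
If $V$ satisfies Condition \ref{con:random}, then almost surely it satisfies Condition \ref{con:det} with $\sigma=1/8$ and $\theta=1$.
\end{prop}

\begin{prop}\label{prop:key}
Suppose Condition \ref{con:det}.
There exist $N$ and $C$ such that for all $z$ with $|\re z|\le\Lambda$, $|\im z|\le1$ and all $u\in\mathcal D(H)$
\begin{equation}\label{key}
\tn{w}^2\le C\Big(|\langle Dw,g\rangle|+|\im z|\,\|u\|^2+\|g\|^2\Big).
\end{equation}
\end{prop}

They are proved in Subsections 3.1 and 3.2, and the theorems are deduced in Subsection 3.3.

\subsection{Averaging of the random force}

In this subsection we work in the original coordinates, and constants depend only on $d$, $r_0$ and $M$.
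We use the matrix Hoeffding inequality of Tropp \cite[Theorem 1.3]{t} in the following form.
Let $X_j$ be finitely many independent random Hermitian matrices of size $n_0$.
Assume that $\mathbb EX_j=0$ and that $X_j^2\le Y_j$ almost surely, with deterministic matrices $Y_j\ge0$.
Then
\begin{equation}\label{tropp}
\mathbb P\Big(\Big\|\sum_jX_j\Big\|\ge t\Big)\le2n_0\exp\Big(-\frac{t^2}{8\|\sum_jY_j\|}\Big)\qquad(t>0).
\end{equation}

Let $n\ge4$ be an integer, and put
$$
\kappa=\sqrt n,\qquad \ell=4\lceil n^{1/4}\rceil,\qquad h=\kappa^{-3/8}.
$$
Note that $h\le 1\le h\ell$.
Let $Q$ be a cube of side $\ell$ with edges parallel to the axes.
Denote by $P$ the orthogonal projection in $L^2(Q)$ onto the span of the exponentials $e^{i\xi\cdot x}$ with
$$
\xi\in(2\pi/\ell)\Z^d,\qquad \big||\xi|-\kappa\big|\le h .
$$
Its rank is at most $Cn^d$.

\begin{lem}\label{lem:trace}
For every ball $B$ of radius $r_0$ we have $\|\mathbf 1_{B\cap Q}P\|^2\le Ch$.
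\end{lem}

\begin{proof}
Divide the admissible frequencies into $d$ disjoint classes, such that $|\xi_i|\ge|\xi|/\sqrt d\ge\kappa/(2\sqrt d)$ in the $i$-th class.
Suppose that $\xi$ and $\tilde\xi$ belong to this class, differ only in the $i$-th coordinate, and satisfy $\xi_i\tilde\xi_i>0$.
Then $|\xi_i^2-\tilde\xi_i^2|\le4\kappa h$, so $|\xi_i-\tilde\xi_i|\le4\sqrt d\,h$.
Thus, once the other coordinates are fixed, $\xi_i$ takes at most $Ch\ell$ values.

Let $f$ have all its frequencies in the $i$-th class.
Apply Parseval's identity in the other $d-1$ variables, and the Cauchy--Schwarz inequality to the sum over $\xi_i$.
This shows that the integral of $|f|^2$ over any section $\{x_i=\mathrm{const}\}$ of $Q$ is at most $Ch\|f\|^2$.
Integrating over an interval of length $2r_0$ in $x_i$, and adding the $d$ classes, we obtain the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:random}]
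Let $G=\partial_{x_i}V$ be one component of $\nabla V$, and let $G_j=\partial_{x_i}(V_j-\mathbb EV_j)$.
Since $\mathbb EV$ is constant, $G=\sum_jG_j$.
Also $|G_j|\le2M\mathbf 1_{B_j}$, where $B_j=B(j,r_0)$.
We restrict these functions to $Q$ and consider $X_j=PG_jP$ on the range of $P$.
These matrices are independent and centred, and only finitely many are non-zero.
By Lemma \ref{lem:trace},
$$
X_j^2=PG_j(\mathbf 1_{B_j}P\mathbf 1_{B_j})G_jP\le Ch\,P\mathbf 1_{B_j}P=:Y_j .
$$
The balls $B_j$ have bounded overlap, so $\|\sum_jY_j\|\le Ch$.
Now \eqref{tropp} with $t=\kappa^{-1/8}$ gives
$$
\mathbb P\big(\|PGP\|\ge\kappa^{-1/8}\big)\le Cn^d\exp(-n^{1/16}/C).
$$
For each $n$, consider the $O(n^{5d})$ cubes $Q$ whose centres lie in $\Z^d\cap B(0,2n^5)$.
By the Borel--Cantelli lemma, almost surely $\|PGP\|\le\kappa^{-1/8}$ for all large $n$, all these cubes and all $i$.
Fix such a realization.

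Let $k$ be large, $|c|\le k^{10}$ and $w\in C_0^\infty(B(c,\sqrt k))$, and put $n=\lceil k^2\rceil$.
One of the above cubes contains $\supp w$ in its interior, so $w$ extends to a smooth periodic function.
Outside the shell defining $P$ we have $\big||\xi|^2-n\big|\ge\kappa h$.
Therefore
$$
\|(1-P)w\|\le\kappa^{-5/8}\|(\Delta+n)w\|\le k^{-5/8}\big(\|(\Delta+k^2)w\|+\|w\|\big).
$$
Since
$$
|\langle w,Gw\rangle|\le\|PGP\|\,\|w\|^2+2\|G\|_\infty\|w\|\,\|(1-P)w\|,
$$
we obtain \eqref{shell} with $\sigma=1/8$ for all large $k$.
The remaining values of $k$ are covered by increasing the constant in \eqref{shell}.
\end{proof}

\subsection{The commutator estimate}

We return to the setting of Section 2, and divide space by means of
$$
\zeta=1-\chi(4s/K).
$$
This function satisfies $|\nabla^j\zeta|\le C_jS^{-j}$, because $S=s$ is comparable to $K$ on $\supp\nabla\zeta$.
By \eqref{phi},
\begin{align}
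&S=s\ge4N\quad\text{and}\quad|y|\le s^4&&\text{on }\supp\zeta,\label{outer}\\
&\partial\varphi=\tau&&\text{on }\supp(1-\zeta^2).\label{inner}
\end{align}
On $\supp\zeta$ the random force is controlled by averaging.
On $\supp(1-\zeta^2)$ it will be controlled by the weight.

\begin{lem}\label{lem:outer}
Suppose Condition \ref{con:det}.
For all large $N$ and all $u\in C_0^\infty(\R^d)$,
$$
\Big|\int a\zeta^2(\partial V)|w|^2dx\Big|\le CN^{-\sigma/4}\Big(\tn{w}^2+\int a(\partial\varphi)|\partial w|^2dx\Big)+C\|g\|^2 .
$$
\end{lem}

\begin{proof}
Take a smooth dyadic quadratic partition of unity in $s$.
Multiply its member with $s\sim2^\nu$ by the members of a smooth quadratic partition of unity of $\R^d$ whose mesh is a small fixed multiple of $2^{\nu/4}$.
This gives real functions $\chi_i$, with supports of bounded overlap, such that $\sum_i\chi_i^2=1$ on $\{s\ge1\}$.
At every point of $\supp\chi_i$ we have
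$$
\operatorname{diam}(\supp\chi_i)<\theta s^{1/4},\qquad|\nabla^j\chi_i|\le C_js^{-j/4}.
$$

Let $b_i=a^{1/2}\zeta\chi_i$.
Whenever $b_i\ne0$, choose $c_i=(s_i,y_i)\in\supp b_i$ and put $k_i=\sqrt{s_i}$.
Then $\supp b_i\subset B(c_i,\theta\sqrt{k_i})$.
By \eqref{outer}, $|c_i|\le2s_i^4\le\theta k_i^{10}$ if $N$ is large.
Hence \eqref{shell} applies to $b_iw$ with $k=k_i$.
We have
$$
(\Delta+k_i^2)(b_iw)=b_i(\Delta+s)w+(s_i-s)b_iw+2\nabla b_i\cdot\nabla w+(\Delta b_i)w .
$$
On $\supp b_i$ the numbers $s$ and $s_i$ are comparable, $|s_i-s|\le Cs^{1/4}$, and $|\nabla^jb_i|\le C_ja^{1/2}s^{-j/4}$.
Since $\sum_i|b_iw|^2=a\zeta^2|w|^2$, summation over $i$ gives
\begin{equation}\label{sum}
\begin{split}
&\Big|\int a\zeta^2(\partial V)|w|^2dx\Big|\\
&\quad\le C\int_{\supp\zeta}as^{-\sigma/2}\Big(|w|^2+s^{-1}|\nabla w|^2+s^{-1/2}|(\Delta+s)w|^2\Big)dx .
\end{split}
\end{equation}
By \eqref{eq}, \eqref{phibounds} and $0\le\partial\varphi\le\tau$,
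$$
|(\Delta+s)w|^2\le C\Big(|w|^2+(\partial\varphi)|\partial w|^2+S^{-6}|\nabla w|^2+|g|^2\Big).
$$
We insert this in \eqref{sum}.
The lemma follows, because $\delta\le\sigma/4$ implies that $s^{-\sigma/2}\le N^{-\sigma/4}$ and $as^{-\sigma/2}\le2N^{-\sigma/4}m$ on $\supp\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let first $u\in C_0^\infty(\R^d)$.
Put
$$
J=\int a(\partial\varphi)|\partial w|^2dx\ge0,\qquad
e=a(1-\partial V)|w|^2+(2a'+3a\,\partial\varphi)|\partial w|^2 .
$$
The integral in \eqref{comm} equals
$$
J+\int(1-\zeta^2)e\,dx+\int\zeta^2e\,dx .
$$

We begin with the term containing $1-\zeta^2$.
Let $b=a(1-\zeta^2)\ge0$, so that $|\partial b|\le CaS^{-1}\le CN^{\delta-1}m$.
Integration by parts removes the derivative from $V$:
\begin{align*}
-\int b(\partial V)|w|^2dx&=\int(\partial b)V|w|^2dx+2\re\int bV\bar w\,\partial w\,dx\\
&\ge-CN^{\delta-1}\tn{w}^2-\int b\Big(\tfrac12|w|^2+2\|V\|_\infty^2|\partial w|^2\Big)dx .
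\end{align*}
By \eqref{inner} and $|a'|\le Ca/N$, the total coefficient of $b|\partial w|^2$ is at least
$$
3\tau-2\|V\|_\infty^2-C/N,
$$
which is positive for large $N$.
Using $a\ge m$, we conclude that
\begin{equation}\label{in}
\int(1-\zeta^2)e\,dx\ge\frac12\int(1-\zeta^2)m|w|^2dx-CN^{\delta-1}\tn{w}^2 .
\end{equation}

We turn to the term containing $\zeta^2$.
By \eqref{virial} and \eqref{outer}, the function $\rho=-2a'\zeta^2$ is non-negative.
It satisfies the hypothesis of Lemma \ref{lem:energy} with $\beta=3/2$.
From $|\partial w|\le|\nabla w|$, \eqref{energy} and \eqref{virial} we get
\begin{align*}
&\int\zeta^2\big(a|w|^2+2a'|\partial w|^2\big)dx\\
&\qquad\ge\int\zeta^2(a+2sa')|w|^2dx-C\int S^{-3/2}\big(|w|^2+|g|^2\big)dx\\
&\qquad\ge2\delta\int\zeta^2m|w|^2dx-CN^{\delta-1}\tn{w}^2-C\|g\|^2 .
\end{align*}
We drop the non-negative term $3a\zeta^2(\partial\varphi)|\partial w|^2$ and apply Lemma \ref{lem:outer}.
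Since $N^{\delta-1}\le N^{-\sigma/4}$, this yields
\begin{equation}\label{out}
\int\zeta^2e\,dx\ge2\delta\int\zeta^2m|w|^2dx-CN^{-\sigma/4}\big(\tn{w}^2+J\big)-C\|g\|^2 .
\end{equation}

Combining \eqref{comm}, \eqref{in} and \eqref{out}, and using $2\delta\le1/2$, we arrive at
\begin{align*}
2\delta\int m|w|^2dx+J\le{}&2|\langle Dw,g\rangle|+2|\im z|\,\|Dw\|\,\|w\|+C\|g\|^2\\
&+CN^{-\sigma/4}\big(\tn{w}^2+J\big).
\end{align*}
All constants are independent of $N$.
In view of \eqref{triple}, we can fix $N$ so large that the last term is absorbed by the left-hand side, up to a multiple of $\|g\|^2$.
By \eqref{Abounded} and $\|w\|\le\|u\|$,
$$
|\im z|\,\|Dw\|\,\|w\|\le C|\im z|\,\|u\|^2+C\|g\|^2 .
$$
One more application of \eqref{triple} gives \eqref{key} for $u\in C_0^\infty(\R^d)$.
By the remark after Lemma \ref{lem:energy}, both sides of \eqref{key} are continuous in the graph norm of $H$.
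Since $C_0^\infty(\R^d)$ is a core, the estimate extends to $\mathcal D(H)$.
\end{proof}

\subsection{Resolvent bound and Rellich's theorem}

From now on $N$ is fixed as in Proposition \ref{prop:key}, and constants may depend on it.

\begin{proof}[Proof of Theorem \ref{thm:det}(1)]
Choose $\delta=\min\{\sigma/4,\,2\gamma-1/2\}$, and put $\Omega=m^{1/2}e^\varphi\le1$.
It suffices to consider $0<|\im z|\le1$.
Let $f\in\mathcal H$ with $\Omega^{-1}f\in\mathcal H$, and let $u=(H-z)^{-1}f$.
Then $g=e^\varphi f$, and $\varphi\le0$ implies
$$
\|g\|\le\|m^{-1/2}g\|\le\|\Omega^{-1}f\| .
$$
Since $|Dw|\le C(S^{-1/2}|\nabla w|+|w|)$, we have
$$
|\langle Dw,g\rangle|\le C\tn{w}\,\|\Omega^{-1}f\| .
$$
Moreover, by the self-adjointness of $H$,
$$
|\im z|\,\|u\|^2=|\im\langle u,f\rangle|\le\|\Omega u\|\,\|\Omega^{-1}f\|\le\tn{w}\,\|\Omega^{-1}f\| .
$$
Thus \eqref{key} gives $\|\Omega u\|\le\tn{w}\le C\|\Omega^{-1}f\|$, that is,
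$$
\|\Omega(H-z)^{-1}\Omega\|\le C .
$$

It remains to compare the weights.
By the choice of $\delta$ we have $(1+|s|)^{-\gamma}\le Cm^{1/2}$.
By \eqref{phi}, for every $\varepsilon>0$,
$$
-\varphi\le\tau(2K-s)_+\le\tau(\varepsilon|y|^{1/2}-s)_++C_\varepsilon .
$$
Hence $\Xi_{\gamma,\tau}\le C\Omega$.
Since $\varepsilon$ is arbitrary, the same conclusion holds after undoing the dilation of Section 2, with $\tau$ multiplied by the dilation factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}(2)]
Take $z=\lambda$, $\Lambda>|\lambda|$ and $\delta=\sigma/4$.
By elliptic regularity $u\in H^2_{\rm loc}(\R^d)$.
For large $R$ put
$$
n_R=\int_{R/2\le s\le4R}|u|^2dx .
$$
Since $u\in\mathcal B_0^*$, we have $n_R=o(R^{1/2})$ as $R\to\infty$.
On the strip $\{R/2\le s\le4R\}$ the equation gives $|\Delta u|\le CR|u|$.
Caccioppoli's inequality on unit balls, summed over a covering of $\{R\le s\le2R\}$, shows that
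\begin{equation}\label{cacc}
\int_{R\le s\le2R}|\nabla u|^2dx\le CRn_R .
\end{equation}

Let $u_R=\chi(s/R)u$, which belongs to $\mathcal H$.
The function
$$
(H-\lambda)u_R=-2R^{-1}\chi'(s/R)\,\partial u-R^{-2}\chi''(s/R)\,u
$$
is supported in $\{R\le s\le2R\}$, and by \eqref{cacc} its squared norm is at most $CR^{-1}n_R$.
In particular $u_R\in\mathcal D(H)$.
Let $w_R=e^\varphi u_R$ and $g_R=e^\varphi(H-\lambda)u_R$.
On $\{R\le s\le2R\}$ we have $|Dw_R|\le C(R^{-1/2}|\nabla u|+|u|)$, so the integral of $|Dw_R|^2$ over this strip is at most $Cn_R$.
Proposition \ref{prop:key} now gives
$$
\int_{s\le R}me^{2\varphi}|u|^2dx\le\tn{w_R}^2\le C\big(R^{-1/2}+R^{-1}\big)n_R .
$$
The right-hand side tends to zero as $R\to\infty$.
Since $me^{2\varphi}$ is strictly positive, $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:random}, Condition \ref{con:det} holds on an event of probability one, and this event does not depend on $F$.
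On it, Theorem \ref{thm:det} and Corollary \ref{cor} apply to every $F\ne0$.
\end{proof}

\end{document}
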